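\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\pD}{{}^{\mathrm p}D}

\title[Optimal error terms for sums of class numbers]{Optimal error terms for sums of Hurwitz class numbers and for the sphere problem over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove function field analogues of the conjectured error terms in Gauss's mean value formula for class numbers and in the Gauss sphere problem. Over $\F_q[T]$, with $q$ fixed and of large characteristic, the sum of the Hurwitz class numbers over any interval of discriminants is given by two explicit terms, with an error hardly larger than a single class number. Errors of the same quality hold for all positive integral moments of class numbers, and for lattice points in shells around an arbitrary three-dimensional ellipsoid. The proof degenerates the interval by a weighted scaling and bounds the singularities of the limit.
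\end{abstract}

\maketitle

\section{Introduction}
This paper determines the exponent of the error term in Gauss's mean value formula for class numbers over $\F_q[T]$, up to a quantity which tends to zero as the characteristic grows. Our starting point is the work of Beckwith, Diamantis, Gupta, Rolen and Thalagoda \cite{BDGRT} on weighted sums of Hurwitz class numbers. We first explain the problem and the main application. Further results and the method are described in Section \ref{sec:general}.

\subsection{Motivating example: the mean value of class numbers}
For the classical Hurwitz class numbers, write
$$
\sum_{1\le n\le x}H(n)=\frac{\pi}{18}x^{3/2}-\frac x4+E(x).
$$
In \cite{BDGRT}, mock modularity is used to expand $\sum_{n\le x}H(n)(x-n)^\rho$ in Bessel functions for $\rho>0$, and to obtain an asymptotic formula for $\rho>1$. The central question behind such formulas is the unweighted one. It is conjectured that
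\begin{equation}\label{eq:conj}
E(x)\ll x^{1/2+\epsilon},
\end{equation}
so that the error is essentially no larger than one term of the sum. The companion conjecture in the sphere problem is that a ball of radius $R$ contains $\frac{4\pi}{3}R^3+O(R^{1+\epsilon})$ points of $\mathbb Z^3$.

Both conjectures are far out of reach. In the sphere problem, the exponent $4/3$ of Chen and Vinogradov was lowered to $29/22$ by Chamizo and Iwaniec \cite{CI}, to $21/16$ by Heath-Brown \cite{HB}, and to $55/42$ by Bellotti and Kerr \cite{BK}. The last two authors reach $1.3044\ldots$ using the recently announced quasi-Riemann hypothesis. For class numbers, Jia, Luo, Song and Xiong \cite{JLSX} obtained the corresponding exponent $55/84$. The Generalized Riemann Hypothesis is known to give $5/4$ in the sphere problem (see \cite{BK}), which corresponds to $5/8$ in \eqref{eq:conj}.

Now let $q$ be a power of an odd prime $p$, let $A=\F_q[T]$, and put $|X|=q^{\deg X}$. A nonzero polynomial is \emph{imaginary} if its degree is odd or its leading coefficient is a nonsquare, and \emph{real} otherwise. For $X\in A$ of degree $n\ge1$ and $0\le t\le n$, consider the interval
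$$
I(X,t):=\{D\in A:\deg(D-X)<t\},
$$
which has $q^t$ elements. If $I(X,n)$ is ordered lexicographically, each initial segment is a disjoint union of at most $qn$ intervals. The analogue of \eqref{eq:conj} is therefore a bound which is uniform over all intervals. For $k\ge 1$ set
\begin{equation}\label{eq:eta}
\eta_k:=\frac1{2p}+(8k+5)\frac{\log(4k+18)}{\log q}.
\end{equation}
Theorem \ref{thm:hurwitz} and Corollary \ref{cor:sharp} give the following.

\begin{theorem*}
Let $X$ be imaginary of degree $n\geq 1$. Put $\kappa=\sqrt q/(q-1)$ if $n$ is odd and $\kappa=2q/(q^2-1)$ if $n$ is even. For all $0\le t\le n$, the Hurwitz class numbers of $A$ satisfy
$$
\sum_{D\in I(X,t)}H(D)=q^t\left(\kappa|X|^{1/2}-\frac1{q-1}\right)+O_q\left(|X|^{1/2+\eta_1}\right).
$$
For every odd $n$ and every $0\le t<(n-1)/2$, the error is $\gg_q|X|^{1/2}$ for some $X$.
\end{theorem*}

Since $q\ge p$, we have $\eta_1<\epsilon$ as soon as $p$ is large in terms of $\epsilon$. Thus \eqref{eq:conj} holds, for any given $\epsilon$, over every fixed finite field of sufficiently large characteristic.

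\subsection{Moments, ellipsoids and the method}\label{sec:general}
The same precision holds for higher moments, for real as well as imaginary discriminants. Over $\mathbb Z$, Wolke's theorem on the $k$th moment of class numbers has error $O(x^{k/2+3/4+\epsilon})$ (see \cite[\S1.1]{BDGRT}). Theorem \ref{thm:moments} compares the $k$th moment over any interval with its mean over $I(X,n)$, with error $O(|X|^{k/2+\eta_k})$. This is again about the size of one term.

For the sphere problem, let $K_\infty=\F_q((1/T))$, with Haar measure giving $\{|x|<1\}$ volume one. Anisotropic forms play the role of positive definite forms. Theorem \ref{thm:sphere} treats all of them, rational or not, and all centers.

\begin{theorem*}
Let $Q$ be an anisotropic ternary quadratic form over $K_\infty$. For $\xi\in K_\infty^3$, $X\in K_\infty$ with $|X|=R^2\ge1$, and $0<Y\le|X|$, the number of points of $A^3+\xi$ in the shell $\{|Q(w)-X|<Y\}$ equals the volume of the shell plus
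$$
O_{q,Q}\left(R^{1+\frac1{2p}+\frac{5\log17}{\log q}}\right).
$$
\end{theorem*}

The mean value of class numbers over all polynomials with a given leading term was found by Hoffstein and Rosen \cite{HR}. Andrade \cite{And} and Lumley \cite{Lum} studied squarefree discriminants of a given degree, and Yiasemides \cite{Yia} computed the variance of lattice point counts in elliptic annuli. The closest works on individual short intervals are those of Sawin \cite{Saw} on divisor functions and of Sawin and Shusterman \cite{SS} on character sums, which both approach square-root cancellation. For our problem, square-root cancellation in $D$ would only give the error $|X|^{1/2+\epsilon}q^{t/2}$. We have to remove the factor $q^{t/2}$.

Our method builds on \cite{Saw}, which in turn follows Katz's appendix to \cite{Hoo} and work of Hast and Matei \cite{HM}. We take two ideas from there. The first is that semiperversity turns a bound for a singular locus into vanishing of cohomology. The second is that differentiation, as in the Mason--Stothers theorem, bounds that locus up to an inseparable part; this is the source of the term $1/(2p)$. We apply them to the sum of $\left(\frac Dm\right)$ over $D$ and $m$ together. Rescaling $T$ moves every interval to the one centered at a monomial $cT^n$. Near the limit we trivialize the family, except where $m$, $D$ and $D'$ have a common factor of degree greater than $t$. Such a factor divides $TD'-nD$, which has degree less than $t$ and so must vanish.

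We do not improve the exponents over $\mathbb Z$, and we do not know whether the term $1/(2p)$ is needed. The numerical constants in the exponents have not been optimized.

Section \ref{sec:prelim} contains the geometric tools, and Section \ref{sec:class} the facts we need about class numbers. The main estimate and the theorem on moments are proved in Section \ref{sec:main}. Section \ref{sec:appl} treats Hurwitz class numbers, other special $L$-values and ellipsoids. In Section \ref{sec:sharp}, an exact summation formula shows that the exponent $1/2$ cannot be lowered.

\section{Geometric preliminaries and a specialization lemma}\label{sec:prelim}
\subsection{Preliminaries}
Let $\F$ be an algebraic closure of $\F_q$. Let $\chi$ be the quadratic character of $\F_q$, with $\chi(0)=0$, and let $\psi$ be a nontrivial additive character. Their compositions with the norm and the trace from $\F_{q^e}$ are written $\chi^{(e)}$ and $\psi^{(e)}$.

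We say that a sequence $(S_e)_{e\ge1}$ has \emph{length at most $B$} if $S_e=\sum_i\varepsilon_i\omega_i^e$ for at most $B$ complex numbers $\omega_i$ and signs $\varepsilon_i$. For such a sequence,
\begin{equation}\label{eq:power}
S_e=O(\Theta^e)\text{ as }e\to\infty\quad\Longrightarrow\quad|S_1|\le B\Theta,
\end{equation}
whatever the implied constant. Indeed, after cancelling opposite terms, each nonzero $\omega_i$ gives a pole $1/\omega_i$ of $\sum S_ez^e$, so $|\omega_i|\le\Theta$.

\begin{proposition}[Bombieri \cite{Bom}]\label{prop:bom}
If $f\in\F_q[x_1,\dots,x_N]$ has degree at most $\delta$, then the sequence $\sum_{x\in\F_{q^e}^N}\psi^{(e)}(f(x))$ has length at most $(4\delta+5)^N$.
\end{proposition}

We use constructible $\mathbb Q_\ell$-complexes with $\ell\ne p$, and take cohomology over $\F$. A \emph{cone} is a closed subscheme of an affine space defined by weighted homogeneous polynomials, all coordinates having positive integral weights. Every irreducible component of a cone is stable under $\mathbb G_m$, and hence contains the origin $o$. By Krull's principal ideal theorem, adding one homogeneous equation of positive weight lowers the dimension of a cone by at most one.

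\begin{proposition}[Springer; see {\cite[Lemma 6]{Bra}}]\label{prop:contr}
If $\mathcal G$ is a $\mathbb G_m$-equivariant complex on a cone $C$, then $R\Gamma_c(C,\mathcal G)\cong i_o^!\mathcal G$, where $i_o$ is the inclusion of the origin.
\end{proposition}

Write $\mathcal G\in\pD^{\le a}$ if $\dim\operatorname{supp}\mathcal H^b(\mathcal G)\le a-b$ for all $b$.

\begin{proposition}[{\cite[4.1.1, 4.2.4]{BBD}}]\label{prop:artin}
If $j$ is an affine morphism, then $Rj_*$ preserves $\pD^{\le a}$. If $\mathcal G\in\pD^{\le a}$ has support of dimension at most $\sigma$, then $H^b_c(\mathcal G)=0$ for $b>a+\sigma$.
\end{proposition}

\subsection{Specialization along a cone}
Let $C$ be a cone over $\F_q$, one of whose coordinates, $\lambda$, has weight one. Let $C_0$ and $C_1$ be the fibers $\lambda=0$ and $\lambda=1$. Let $\phi$ be a weighted homogeneous polynomial of even weight over $\F_q$; we allow $\phi=1$. For a subscheme $V\subset C$ put
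$$
S_e(V):=\sum_{x\in V(\F_{q^e})}\chi^{(e)}(\phi(x)).
$$
Call $x\in C_0(\F)$ \emph{good} if it has an \'etale neighborhood $U$ in $C_\F$ with a morphism $\pi\colon U\to\A^M$, $M\ge0$, such that $(\lambda,\pi)\colon U\to\A^{1+M}$ is smooth and $\phi$ is the product of a unit on $U$ and a polynomial in $\pi$.

\begin{lemma}\label{lem:spec}
Suppose that $\dim C_0\le d$, and that every point of $C_0(\F)$ outside a closed subset $Z$ of dimension at most $\sigma$ is good. Then
$$
S_e(C_1)-S_e(C_0)=O\left(q^{e(d+\sigma+1)/2}\right)\qquad\text{as }e\to\infty.
$$
If $Z$ is empty, then $S_e(C_1)=S_e(C_0)$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the Kummer sheaf $\mathcal L_\chi(\phi)$ on $C$, extended by zero across $\phi=0$. It is $\mathbb G_m$-equivariant because $\phi$ has even weight. Let $i\colon C_0\to C$ be the inclusion and $j$ the complementary open immersion, which is affine. Consider the triangle
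\begin{equation}\label{eq:tri}
i_*i^!\mathcal F\to\mathcal F\to Rj_*j^*\mathcal F\to .
\end{equation}
As $o\in C_0$, we have $i_o^!Rj_*=0$. So Proposition \ref{prop:contr} gives $R\Gamma_c(C,Rj_*j^*\mathcal F)=0$, and hence $H^b_c(C_0,i^!\mathcal F)\cong H^b_c(C,\mathcal F)$ for all $b$.

The pullback under $\lambda$ of the class of $0\in\A^1$ defines a Gysin map
$$
i^*\mathcal F(-1)[-2]\to i^!\mathcal F.
$$
Let $\mathcal K$ be its mapping cone. Near a good point, $C_0\subset C$ is a smooth pair of codimension one over $\A^M$, and $\mathcal F$ is \'etale locally a pullback from $\A^M$. By relative purity \cite[XVI, \S3]{SGA4}, the Gysin map is an isomorphism there. Thus $\mathcal K$ is supported on $Z$.

Since $\dim C\le d+1$, we have $\mathcal F\in\pD^{\le d+1}$. Proposition \ref{prop:artin} and \eqref{eq:tri} then give $i^!\mathcal F\in\pD^{\le d+2}$. Also $i^*\mathcal F[-2]\in\pD^{\le d+2}$. Therefore $\mathcal K\in\pD^{\le d+2}$, and $H^b_c(\mathcal K)=0$ for $b>d+\sigma+2$. We obtain Frobenius-equivariant isomorphisms
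$$
H^{b-2}_c(C_0,\mathcal F)(-1)\cong H^b_c(C,\mathcal F)\qquad(b>d+\sigma+3).
$$
In every degree $b$, the Frobenius eigenvalues on both sides have modulus at most $q^{b/2}$, by Deligne's theorem \cite[3.3.1]{Del}. The trace formula now gives
$$
S_e(C)-q^eS_e(C_0)=O\left(q^{e(d+\sigma+3)/2}\right).
$$
By scaling, $S_e(C)=S_e(C_0)+(q^e-1)S_e(C_1)$. So the left side equals $(q^e-1)(S_e(C_1)-S_e(C_0))$, which proves the estimate. If $Z$ is empty, the isomorphisms hold in all degrees.
\end{proof}

\section{Class numbers over function fields}\label{sec:class}
\subsection{Notation}
For a nonsquare $D\in A$, let $h(D)$ be the order of the Picard group of $A[\sqrt D]$. If $D$ is imaginary and nonconstant, put $\hh(D)=h(D)$. If $D$ is a nonsquare constant, put $\hh(D)=1/(q+1)$, to account for the extra units. If $D$ is a real nonsquare, let $\hh(D)$ be $h(D)$ times the regulator. For squares put $\hh(D)=0$. The \emph{Hurwitz class number} of an imaginary $D$ is
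$$
H(D):=\sum_{f^2\mid D}\hh(D/f^2).
$$
Here and below, sums over $f$, $m$, $m_i$ and $E$ run over monic polynomials.

Fix $X$ of degree $n\ge1$ with leading coefficient $c$. For a function $F$ on $I(X,n)$, let $\langle F\rangle=\langle F\rangle_n$ be its mean value. For $I=I(X,t)$ put
$$
\Delta(F;I):=\sum_{D\in I}F(D)-q^t\langle F\rangle.
$$
The intervals $I'\subset I(X,n)$ with $q^t$ elements partition $I(X,n)$. Hence
\begin{equation}\label{eq:compare}
|\Delta(F;I)|\le\max_{I'}\Big|\sum_{D\in I}F(D)-\sum_{D\in I'}F(D)\Big|.
\end{equation}

\subsection{$L$-functions and complete mean values}
Let $\chi_D(m)=\left(\frac Dm\right)$ be the Jacobi symbol and $L(s,\chi_D)=\sum_m\chi_D(m)|m|^{-s}$. We have
$$
\chi_D(m)=\chi(\Res(m,D)),\qquad\Res(m,D)=\prod_{m(\beta)=0}D(\beta),
$$
where roots are counted with multiplicity. Put $L(D)=L(1,\chi_D)$ for nonsquare $D$, and $L(D)=0$ for squares. Artin's class number formula, together with the formula for the class number of an order \cite[Chapter 17]{Ros}, states that
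\begin{equation}\label{eq:cnf}
\hh(D)=\gamma|D|^{1/2}L(D).
\end{equation}
Here $\gamma=q^{-1/2}$ for odd degree, $\gamma=2/(q+1)$ for imaginary $D$ of even degree, and $\gamma=1/(q-1)$ for real $D$.

For $D\in I(X,n)$ let $L^\flat(D)=\sum_{\deg m<n}\chi_D(m)/|m|$. By quadratic reciprocity, $L(D)=L^\flat(D)$ unless $D=cE^2$. In that exceptional case, M\"obius inversion gives
\begin{equation}\label{eq:exc}
\begin{split}
L^\flat(cE^2)&=\sum_{f\mid E}\frac{\mu(f)}{|f|}\sum_{\deg f\le r<n}\chi(c)^r,\\
L(cE^2)&=\frac12\sum_{f\mid E}\frac{\mu(f)(-1)^{\deg f}}{|f|}\qquad\text{if }\chi(c)=-1.
\end{split}
\end{equation}
In all cases $|L(D)|$ and $|L^\flat(D)|$ are at most $n$.

\begin{lemma}\label{lem:exc}
For $k\ge1$ we have $|\Delta(L^k-(L^\flat)^k;I)|\le2n^{2k}$.
\end{lemma}

\begin{proof}
We may assume that $n$ is even. Each expression in \eqref{eq:exc} has the form $\sum_{f\mid E}b(f)$ with $\sum_{\deg f\le n/2}|b(f)|\le n^2$. Let $F_f$ be the indicator function of $\{cE^2:f\mid E\}$. Products of such indicators are again such indicators, so $L^k-(L^\flat)^k=\sum_fb_k(f)F_f$ with $\sum|b_k(f)|\le2n^{2k}$.

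If $t\le n/2$, an interval $I'$ contains at most one $cE^2$. If $t>n/2$, the $E$ with $cE^2\in I'$ form an interval with $q^{t-n/2}$ elements. The number of multiples of $f$ among them is either independent of $I'$ or always at most one. So $|\Delta(F_f;I)|\le1$ by \eqref{eq:compare}.
\end{proof}

The formulas for $\langle\hh\rangle$ in the next lemma are of the kind found in \cite{HR}. We include the computation in our normalization.

\begin{lemma}\label{lem:mean}
If $X$ is imaginary, then with $\kappa$ as in the introduction,
$$
\langle\hh\rangle=(1-q^{-2})\kappa|X|^{1/2}-\frac1q,\qquad\langle H\rangle=\kappa|X|^{1/2}-\frac1{q-1}.
$$
If $X$ is real, then $(q-1)\langle\hh\rangle=(1+q^{-1})|X|^{1/2}-2-(1-q^{-1})(n-1)$.
\end{lemma}

\begin{proof}
If $m$ is a nonsquare of degree less than $n$, then $\chi_D(m)$ has mean zero. Among pairs of monic polynomials of given positive degrees, the proportion of coprime pairs is $1-q^{-1}$. Therefore
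$$
\langle L^\flat\rangle=1+(1-q^{-1})\sum_{1\le i<n/2}q^{-i}=1+q^{-1}-q^{-\lceil n/2\rceil}.
$$
For even $n$, the mean of $L^\flat(cE^2)$ over $E$ is $1+(1-q^{-1})\sum_{r=1}^{n-1}\chi(c)^r$. If $\chi(c)=-1$, the mean of $L(cE^2)$ is $(1+q^{-1})/2$ by \eqref{eq:exc}. The polynomials $cE^2$ make up a proportion $q^{-n/2}$ of $I(X,n)$. With \eqref{eq:cnf}, this gives the formulas for $\langle\hh\rangle$. The formula for $\langle H\rangle$ follows by induction from $\langle H\rangle_n=\langle\hh\rangle_n+q^{-1}\langle H\rangle_{n-2}$, starting with $\langle H\rangle_0=1/(q+1)$ and $\langle H\rangle_1=1$.
\end{proof}

\section{A character sum estimate for all intervals}\label{sec:main}
We now come to the main estimate. For a tuple $\mathbf r=(r_1,\dots,r_k)$ of nonnegative integers with sum $r$, put
$$
F_{\mathbf r}(D):=\sum_{\deg m_1=r_1}\cdots\sum_{\deg m_k=r_k}\chi_D(m_1\cdots m_k).
$$

\begin{theorem}\label{thm:main}
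Let $I=I(X,t)$ with $\deg X=n\ge1$ and $0\le t\le n$. If $r\le t$, then $\Delta(F_{\mathbf r};I)=0$. In general,
$$
|\Delta(F_{\mathbf r};I)|\le2(4k+17)^{5n+8r}\,q^{r+\frac t{2p}+\frac12}.
$$
\end{theorem}

The sum has $q^{r+t}$ terms, so the theorem saves almost the whole length of the interval.

\begin{proof}
Write $m=m_1\cdots m_k$. If $r\le t$, every interval with $q^t$ elements covers the residues modulo $m$ evenly, which proves the first assertion. Assume that $r>t$.

Write $X=\sum X_lT^l$, with $X_n=c$. Let $C$ be the affine space whose coordinates are $\lambda$, variables $D_0,\dots,D_{t-1}$, and the nonleading coefficients of the $m_i$. Give $\lambda$ weight $1$, $D_l$ weight $2(n-l)$, and the coefficient of $T^l$ in $m_i$ weight $2(r_i-l)$. On $C$ define
$$
\mathcal D:=\sum_{l=t}^nX_l\lambda^{2(n-l)}T^l+\sum_{l<t}D_lT^l,\qquad\phi:=\Res(m,\mathcal D).
$$
Then $\phi$ is homogeneous of weight $2nr$, and $S_1(C_1)=\sum_{D\in I}F_{\mathbf r}(D)$. The fiber $C_0$ has dimension $r+t$. Its points are the tuples $(D,m_1,\dots,m_k)$ with $\deg(D-cT^n)<t$. Let
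$$
Z:=\{(D,m_1,\dots,m_k)\in C_0:\deg g>t\},\qquad g:=\gcd(m,D,D').
$$

\textbf{Claim 1:} \emph{Every $x\in C_0(\F)\setminus Z$ is good.}

Let $\beta$ run over the distinct roots of $m$ at the point $x$. Let $\mu_\beta$, $\nu_\beta$ and $\nu'_\beta$ be the multiplicities of $\beta$ in $m$, $D$ and $\gcd(D,D')$. Thus $\nu'_\beta=\nu_\beta-1$ if $p\nmid\nu_\beta$, and $\nu'_\beta=\nu_\beta$ otherwise. By assumption,
\begin{equation}\label{eq:few}
\sum_\beta\min(\mu_\beta,\nu'_\beta)=\deg g\le t.
\end{equation}
By Hensel's lemma, on an \'etale neighborhood $U$ of $x$ we can factor $m_i=\prod_\beta m_{i,\beta}$ and, for each $\beta$, $\mathcal D=\mathcal D_\beta\mathcal E_\beta$. Here $m_{i,\beta}$ and $\mathcal D_\beta$ are monic, and at $x$ they specialize to the exact powers of $T-\beta$ dividing $m_i$ and $D$. Put $m_\beta=\prod_im_{i,\beta}$, so that $\phi=\prod_\beta\Res(m_\beta,\mathcal D)$. To each $\beta$ we attach two lists of functions on $U$.

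\emph{Type (a): $\mu_\beta\le\nu'_\beta$.} The first list consists of the nonleading coefficients of the $m_{i,\beta}$. The second consists of the $\mu_\beta$ coefficients of the remainder of $\mathcal D$ modulo $m_\beta$. Then $\Res(m_\beta,\mathcal D)$ is a polynomial in these functions.

\emph{Type (b): $\mu_\beta>\nu'_\beta$.} Let $\tau$ be the mean of the roots of $\mathcal D_\beta$ if $p\nmid\nu_\beta$, and the constant $\beta$ otherwise. The first list consists of the nonleading coefficients of the $m_{i,\beta}(T+\tau)$. The second consists of the coefficients of $T^l$, $l<\nu'_\beta$, in $\mathcal D_\beta(T+\tau)$. These determine $\mathcal D_\beta(T+\tau)$, because its coefficient of $T^{\nu_\beta-1}$ vanishes when $p\nmid\nu_\beta$. Hence
$$
\Res(m_\beta,\mathcal D)=\Res(m_\beta,\mathcal E_\beta)\,\Res\big(m_\beta(T+\tau),\mathcal D_\beta(T+\tau)\big)
$$
is a unit near $x$ times a polynomial in these functions.

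Let $\pi$ be the map given by all the lists. It remains to show that $d\pi$ is surjective on the tangent space of $C_0$ at $x$. Factorization into coprime monic factors is \'etale. So a tangent vector consists of an arbitrary polynomial $\dot D$ of degree less than $t$ and arbitrary variations $\dot m_{i,\beta}$.

With the $m_i$ held fixed, the variation of the second list at $\beta$ is the image of $\dot D\bmod(T-\beta)^{\min(\mu_\beta,\nu'_\beta)}$ under a linear isomorphism. This is clear in type (a). In type (b) we have $\dot{\mathcal D}_\beta\equiv\dot D/\mathcal E_\beta\pmod{(T-\beta)^{\nu_\beta}}$. Moreover, when $\tau$ is not constant, its variation changes only the coefficient of $T^{\nu_\beta-1}$, which is not in the list.

We can now reach any prescribed variation of $\pi$ in three steps. First choose the $\dot m_{i,\beta}$ of type (a) to fit their first lists. Next choose $\dot D$ to fit all the second lists; this is possible by \eqref{eq:few} and the Chinese remainder theorem. Finally choose the $\dot m_{i,\beta}$ of type (b) to fit their first lists. No step disturbs an earlier one. Thus $(\lambda,\pi)$ is smooth at $x$, and the claim follows after shrinking $U$.

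\textbf{Claim 2:} \emph{We have $\dim Z\le r-t-1+\lceil t/p\rceil$.}

At a point of $Z$, the polynomial $TD'-nD$ is divisible by $g$ and has degree less than $t$. So it is zero, and $D_l=0$ unless $l\equiv n\pmod p$. This confines $D$ to an affine space of dimension at most $\lceil t/p\rceil$. For each $D$ there are finitely many monic divisors $g$, and finitely many monic factorizations $g=g_1\cdots g_k$. For one of these we have $g_i\mid m_i$ for all $i$, which leaves $r-\deg g\le r-t-1$ parameters for the $m_i$.

\textbf{Claim 3:} \emph{The sequence $S_e(C_1)$ has length at most $(4k+17)^{5n+8r}$.}

The degree of the resultant is too large for a direct use of Proposition \ref{prop:bom}, so we pass to Gauss sums. For $b$ of degree less than $r$, let $\varrho$ be the remainder of $Db^2$ modulo $m$, and let $\varrho_{r-1}$ be its coefficient of $T^{r-1}$. This coefficient is a quadratic form in $b$. For $D=1$ its matrix is antitriangular with ones on the antidiagonal. In general that matrix is multiplied by the matrix of multiplication by $D$ modulo $m$. So the determinant is $(-1)^{r(r-1)/2}\Res(m,D)$. For coprime $D$ and $m$ over $\F_{q^e}$, it follows that
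$$
\sum_b\psi^{(e)}(\varrho_{r-1})=\chi(-1)^{er(r-1)/2}\,\mathfrak g_e^{\,r}\,\chi^{(e)}(\Res(m,D)),
$$
where $\mathfrak g_e=-(-\mathfrak g_1)^e$ is the quadratic Gauss sum of $\F_{q^e}$.

Introduce polynomials $y,z,w$ of degrees less than $r$, $n$, $n+r-1$. Regard $\varrho$ as an unknown of degree less than $r$, and impose
$$
Dy+mz=1,\qquad Db^2=mw+\varrho.
$$
Given $D,m,b$, this system has one solution if $\gcd(D,m)=1$ and none otherwise. Counting the coefficients of $D$, $m_i$, $b$, $y$, $z$, $w$, $\varrho$, it has at most $3n+5r$ variables. It consists of at most $2n+3r$ equations of degree at most $k+2$. Detect each equation by summing $\psi^{(e)}$ over one more variable. Up to a factor of the form $\pm\omega^e$, the sequence $S_e(C_1)$ then becomes the exponential sum of a polynomial of degree at most $k+3$ in at most $5n+8r$ variables. Proposition \ref{prop:bom} proves the claim.

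By Claims 1 and 2 and Lemma \ref{lem:spec},
$$
S_e(C_1)-S_e(C_0)=O\left(q^{e(r+\lceil t/p\rceil/2)}\right).
$$
Let $I'\subset I(X,n)$ be another interval with $q^t$ elements, and let $C'$ be its family. The sum over $C_0$ depends on $X$ only through $cT^n$, so $S_e(C'_0)=S_e(C_0)$. Thus $S_e(C_1)-S_e(C'_1)$ satisfies the same bound. The theorem follows from Claim 3, \eqref{eq:power} and \eqref{eq:compare}.
\end{proof}

\subsection{Asymptotic formula for the moments}
Let $d_k$ be the $k$-fold divisor function on $A$, let $\varphi$ be Euler's function, and put $\mathfrak S_k=\sum_fd_k(f^2)\varphi(f)|f|^{-3}$.

\begin{theorem}\label{thm:moments}
Let $k\ge1$ be an integer, let $X$ be real or imaginary of degree $n\ge1$, and let $0\le t\le n$. Then
\begin{equation}\label{eq:moments}
\sum_{D\in I(X,t)}\hh(D)^k=q^t\langle\hh^k\rangle+O_{q,k}\left(|X|^{k/2+\eta_k}\right).
\end{equation}
For $t\le n/2$, one may replace $\langle\hh^k\rangle$ by $\gamma^k\mathfrak S_k|X|^{k/2}$.
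\end{theorem}

For $k=1$ the main term is explicit for all $t$ by Lemma \ref{lem:mean}. This gives both of Gauss's mean value formulas, the imaginary one and the real one.

\begin{proof}
We have $(L^\flat)^k=\sum_{r_1,\dots,r_k<n}q^{-r}F_{\mathbf r}$. Theorem \ref{thm:main} gives
$$
|\Delta((L^\flat)^k;I)|\le2n^k(4k+17)^{(8k+5)n}q^{\frac n{2p}+\frac12}\ll_{q,k}|X|^{\eta_k}.
$$
Lemma \ref{lem:exc} and \eqref{eq:cnf} now give \eqref{eq:moments}.

For the last assertion it suffices to show that $\langle L^k\rangle=\mathfrak S_k+O(|X|^{-1/2+\eta_k})$. Replacing $L$ by $L^\flat$ costs $O(n^kq^{-n/2})$. If $m$ is a nonsquare, Weil's Riemann hypothesis for the character $\left(\frac{\cdot}{m}\right)$ bounds the mean of $\chi_D(m)$ by $2^{\deg m}q^{-n/2}$. If $m=f^2$, the mean is $\varphi(f)/|f|+O(2^{\deg m}q^{-n})$. These errors contribute $O(n^k2^{kn}q^{-n/2})$ in total. Finally, the restrictions $\deg m_i<n$ affect only the terms of $\mathfrak S_k$ with $\deg f\ge n/2$, whose sum is $O_\epsilon(|X|^{-1/2+\epsilon})$.
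\end{proof}

\section{Applications}\label{sec:appl}
\subsection{Hurwitz class numbers}

\begin{theorem}\label{thm:hurwitz}
For imaginary $X$ of degree $n\ge1$ and $0\le t\le n$,
$$
\sum_{D\in I(X,t)}H(D)=q^t\left(\kappa|X|^{1/2}-\frac1{q-1}\right)+O_q\left(|X|^{1/2+\eta_1}\right).
$$
\end{theorem}

\begin{proof}
By Lemma \ref{lem:mean}, the error is $\Delta(H;I)$. Write $H=\sum_{\deg f\le n/2}H_f$, where $H_f(D)=\hh(D/f^2)$ if $f^2\mid D$ and $H_f(D)=0$ otherwise.

If $2\deg f<t$, the quotients $D/f^2$ with $D\in I$ and $f^2\mid D$ form an interval $I_f$ with $q^t/|f|^2$ elements. By Theorem \ref{thm:moments},
$$
\Delta(H_f;I)=\Delta(\hh;I_f)\ll_q\left(|X|/|f|^2\right)^{1/2+\eta_1}.
$$
The sum of these bounds over $f$ is $O_q(|X|^{1/2+\eta_1})$. If $2\deg f\ge t$, every interval with $q^t$ elements contains at most one multiple of $f^2$. Then \eqref{eq:compare} and \eqref{eq:cnf} give $|\Delta(H_f;I)|\le n|X|^{1/2}/|f|$. These $f$ contribute $O(n^2|X|^{1/2})$.
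\end{proof}

\subsection{Other special values of quadratic $L$-functions}
The second application in \cite{BDGRT} concerns Eisenstein series whose coefficients are built from $L(s,\chi_D)$ at integers $s\ge2$. For these values our error term decreases as the interval grows.

\begin{corollary}
Let $\deg X=n$ be odd, $k\ge1$ and $s\ge1$. For $0\le t\le n$,
$$
\sum_{D\in I(X,t)}L(s,\chi_D)^k=q^t\left\langle L(s,\chi_D)^k\right\rangle+O_{q,k}\left(q^{t(1-s)}|X|^{\eta_k}\right).
$$
\end{corollary}

\begin{proof}
Here $L(s,\chi_D)^k=\sum_{r_1,\dots,r_k<n}q^{-rs}F_{\mathbf r}(D)$. By Theorem \ref{thm:main}, only $r>t$ contributes to the error, and then $q^{r(1-s)}\le q^{t(1-s)}$.
\end{proof}

\subsection{The sphere problem}
Our last application uses Lemma \ref{lem:spec} with $\phi=1$.

\begin{theorem}\label{thm:sphere}
Let $Q$ be an anisotropic ternary quadratic form over $K_\infty$. Let $\xi\in K_\infty^3$, let $X\in K_\infty$ with $|X|=R^2\ge1$, and let $0<Y\le|X|$. Put $\Omega=\{w\in K_\infty^3:|Q(w)-X|<Y\}$. Then
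$$
\#\big(\Omega\cap(A^3+\xi)\big)=\operatorname{vol}(\Omega)+O_{q,Q}\left(R^{1+\frac1{2p}+\frac{5\log17}{\log q}}\right).
$$
\end{theorem}

\begin{proof}
We first reduce $Q$. After a change of basis of $A^3$ we may assume that
$$
Q(w)=\sum_ia_i\Big(w_i+\sum_{j>i}\mu_{ij}w_j\Big)^2,\qquad|\mu_{ij}|<1,\quad|a_1|\le|a_2|\le|a_3|.
$$
To see this, take as first basis vector a nonzero lattice vector minimizing $|Q|$. Complete the square and argue by induction on the number of variables. Then subtract multiples of the first vector from the others to get $|\mu_{1j}|<1$. The inequality $|a_1|\le|a_2+a_1\mu_{12}^2|$ forces $|a_1|\le|a_2|$.

Multiplying $Q$ and $X$ by a fixed power of $T$, and scaling $Y$ accordingly, we may assume that $\delta_i:=\deg a_i\ge0$. Let $\alpha_i$ be the leading coefficient of $a_i$, and put
$$
Q_0(w):=\sum_i\alpha_iT^{\delta_i}w_i^2.
$$
The $(i,j)$ entry of the matrix of $Q-Q_0$ has degree less than $(\delta_i+\delta_j)/2$. Moreover $|Q(w)|=\max_iq^{\delta_i}|w_i|^2$, since cancellation among the leading terms would give a nontrivial zero of $Q$ by Hensel's lemma. We use only these two facts, so we may renumber the variables. Below, $O(1)$ depends only on the $\delta_i$.

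Write $X=\sum_{l\le n}X_lT^l$ with $X_n\ne0$. We may assume that $n>\max\delta_i$, that $|\xi_i|<1$, and that $Y=q^t$ for an integer $t\le n$. Suppose first that $t\ge0$.

Points of $\Omega$ satisfy $\deg w_i\le(n-\delta_i)/2$. Let $\omega_i$ be the coefficient of $T^{(n-\delta_i)/2}$ in $w_i$, taken to be zero if $n-\delta_i$ is odd. Then $\sum\alpha_i\omega_i^2=X_n$. We treat each of the at most $q^3$ solutions $\omega$ separately, and number the variables so that $\omega_1\ne0$. Put
$$
s:=\frac{n+\delta_1}2,\qquad N:=\sum_i\Big\lceil\frac{n-\delta_i}2\Big\rceil=\frac{3n}2+O(1).
$$
The box of $w\in K_\infty^3$ with these degree bounds and the given $\omega$ has volume $q^N$. For fixed $w_2,w_3$ in this box, the map $w_1\mapsto Q(w)$ multiplies distances by $q^s$, and its image is the ball $|x-X_nT^n|<q^n$. So the part of $\Omega$ in the box has volume $q^{N-n+t}$.

To count the points $w+\xi$ with $w\in A^3$, take as coordinates the $N$ coefficients $w_{i,l}$ of $T^l$ in $w_i$ with $0\le l<(n-\delta_i)/2$. Give $w_{i,l}$ weight $n-\delta_i-2l>0$. For $t\le l<n$, let $G_l$ be the coefficient of $T^l$ in $Q(w+\xi)-X$. This is a polynomial of degree at most two in the coordinates. Its monomials have weight at most $2(n-l)$, and its part of weight $2(n-l)$ is the coefficient of $T^l$ in $Q_0(w)$.

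Make each $G_l$ homogeneous of weight $2(n-l)$ using a variable $\lambda$ of weight one, and let $C$ be the resulting cone. We have to count $C_1(\F_q)$. The fiber $C_0$ is given by
$$
\deg(D-X_nT^n)<t,\qquad\text{where }D:=Q_0(w).
$$
Let $Z\subset C_0$ be the locus where these $n-t$ equations have dependent differentials. At the other points of $C_0$ the map $\lambda\colon C\to\A^1$ is smooth, so they are good.

\textbf{Claim:} \emph{We have $\dim Z\le n/2-t+t/p+O(1)$, and $Z$ is empty if $t\ge s$.}

Put $y_i=T^{\delta_i}w_i$, so that $\deg y_1=s$. If $w\in Z$, some nonzero linear form on the polynomials of degree less than $n$ kills all $T^l$ with $l<t$, and all $y_iT^l$ with $0\le l<(n-\delta_i)/2$. By the conditions for $i=1$, it factors through $\F[T]/(y_1)$. Hence, up to a scalar, it sends $P$ to the coefficient of $T^{-1}$ in $aP/y_1$, for a monic $a$ of some degree $u<s$. Let $c_i$ be the remainder of $ay_i$ modulo $y_1$. The other conditions give
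\begin{equation}\label{eq:sing}
u<s-t,\qquad\deg c_i<(\delta_1+\delta_i)/2\quad(i=2,3).
\end{equation}
In particular $Z$ is empty if $t\ge s$.

Fix $u<s-t$, and let $V$ be the variety of pairs $(w,a)$ with $w\in C_0$ which satisfy \eqref{eq:sing}. It suffices to bound $\dim V$. Give the coefficient of $T^l$ in $a$ weight $2(u-l)$. Then the coefficient of $T^l$ in $c_i$ is a homogeneous polynomial of weight $2u+n+\delta_i-2l$, so $V$ is a cone. This weight is positive for $l<(\delta_1+\delta_i)/2$. The subcone $V'$ where $c_2=c_3=0$ is therefore cut out by $O(1)$ equations of positive weight, and $\dim V\le\dim V'+O(1)$.

For $(w,a)\in V'$, write $a/y_1=a_0/g$ in lowest terms, with $g$ monic. Then $g$ divides every $y_i$, and
$$
t<\deg g\le s,\qquad\deg a_0<\deg g-t.
$$
Thus $g$ divides both $D=\sum\alpha_iy_iw_i$ and
$$
TD'-nD=\sum_i\alpha_iy_i\big(2Tw_i'+(\delta_i-n)w_i\big).
$$
The last polynomial has degree less than $t$, so it vanishes. As before, this leaves at most $\lceil t/p\rceil$ parameters for $D$, and then finitely many choices for $g$.

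Fix $D$ and $g$. There are at most $\deg g-t$ parameters for $a_0$. Each $w_i$ lies in a space of dimension at most $n/2-\deg g+O(1)$, since $g\mid y_i$. In the equation
$$
\alpha_1T^{\delta_1}w_1^2+\alpha_2T^{\delta_2}w_2^2=D-\alpha_3T^{\delta_3}w_3^2,
$$
the left side is a product of two independent linear forms over $\F[T^{1/2}]$. If the right side is nonzero, unique factorization leaves at most one parameter for $(w_1,w_2)$ once $w_3$ is given. If it is zero, then $w_3$ is determined up to sign, and $w_1$ determines $w_2$ up to sign. So $w$ has at most $n/2-\deg g+O(1)$ parameters. As $a_0$, $g$ and $w$ determine $a$, adding the three counts proves the claim.

Outside $Z$, the fiber $C_0$ is smooth of dimension $N-n+t$. With the claim, this gives $\dim C_0\le n/2+t+O(1)$. Lemma \ref{lem:spec} now shows that
$$
\#C_1(\F_{q^e})-\#C_0(\F_{q^e})=O(\Theta^e),\qquad\Theta=q^{\frac n2+\frac n{4p}+O(1)}.
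$$
Here we used that the difference is zero unless $t<s$. The sequence $\#C_1(\F_{q^e})$ has length at most $17^{N+n-t}$, by Proposition \ref{prop:bom} applied to $\sum_lz_lG_l$ with new variables $z_l$.

The fiber $C_0$ does not depend on $X_t,\dots,X_{n-1}$. By \eqref{eq:power}, the values of $\#C_1(\F_q)$ for two choices of these coefficients differ by at most
$$
2\cdot17^{N+n}\,\Theta\ll_{q,Q}R^{1+\frac1{2p}+\frac{5\log17}{\log q}}.
$$
Their mean over all $q^{n-t}$ choices is $q^{N-n+t}$, which is the volume found above. This proves the theorem for $t\ge0$. For $t<0$, both the count and the volume are at most their values for $t=0$, where the volume is $O_{q,Q}(R)$.
\end{proof}

The exponent $1$ cannot be lowered. If $Q$ has coefficients in $A$ and $\xi=0$, the pigeonhole principle gives arbitrarily large $X\in A$ with $\gg R$ representations, whereas $\operatorname{vol}(\Omega)\to0$ as $Y\to0$.

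\section{A summation formula and optimality}\label{sec:sharp}
We finish with an exact formula for the error in Theorem \ref{thm:hurwitz} in odd degree. For $x\in K_\infty$, let $\mathbf e(x)$ be the value of $\psi$ at the coefficient of $T^{-1}$ in $x$. Put $G(a,m)=\sum_{b\bmod m}\mathbf e(ab^2/m)$. For $a$ coprime to $m$ we have $|G(a,m)|=|m|^{1/2}$.

\begin{proposition}\label{prop:sum}
If $\deg X=n=2v+1$ and $I=I(X,t)$, then
$$
\Delta(H;I)=q^t\sum_{t<\deg m\le v}\frac{q^{v+1-\deg m}-1}{(q-1)|m|}\sum_{\substack{\deg a<\deg m-t\\ \gcd(a,m)=1}}G(a,m)\,\mathbf e\Big(-\frac{aX}m\Big).
$$
\end{proposition}

\begin{proof}
By Artin's reduction theory \cite{Art}, $H(D)$ is the number of pairs $(f,b)$ with $f$ monic, $\deg f\le v$, $b\bmod f$ and $b^2\equiv D\pmod f$. Detecting the congruence by additive characters and reducing the fractions gives
$$
H(D)=\sum_{\deg f\le v}\ \sum_{m\mid f}\frac1{|m|}\sum_{\substack{a\bmod m\\ \gcd(a,m)=1}}G(a,m)\,\mathbf e\Big(-\frac{aD}m\Big).
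$$
Each $m$ has $(q^{v+1-\deg m}-1)/(q-1)$ multiples $f$. The term $m=1$ equals $\langle H\rangle$. For $m\ne1$ and $\deg a<\deg m$, the sum of $\mathbf e(-aD/m)$ over $I$ is $q^t\mathbf e(-aX/m)$ if $\deg a<\deg m-t$, and zero otherwise.
\end{proof}

\begin{corollary}\label{cor:sharp}
Let $n=2v+1$. If $t\ge v$, the error in Theorem \ref{thm:hurwitz} is zero. If $0\le t<v$, its mean square over all $X$ of degree $n$ with a given leading coefficient is at least $(q-1)q^{n-3}$.
\end{corollary}

\begin{proof}
For $t\ge v$ the sum in Proposition \ref{prop:sum} is empty. Distinct fractions $a/m$ in that sum differ by at least $q^{-2v}$ in absolute value, so the functions $X\mapsto\mathbf e(-aX/m)$ are orthonormal. For $t<v$, there are $(q-1)q^{t+1}$ terms with $\deg m=t+1$ and $a\in\F_q^\times$. Each has a coefficient of modulus at least $q^{v-1-(t+1)/2}$. Hence the mean square is at least $(q-1)q^{2v-2}$.
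\end{proof}

\end{document}
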